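# Random walk on the UIPT and the UIPQ travels distance of order $n^{1/4}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on the uniform infinite planar triangulation (UIPT) and quadrangulation (UIPQ) travels graph distance of order $n^{1/4}$ in $n$ steps, with no subpolynomial or logarithmic correction. We also prove that the effective resistance from the root to distance $r$ is of order $\log r$.

## 1. Introduction

Consider the UIPQ, or the UIPT of type I (general), II (loopless) or III (simple). Let $\rho$ be the root vertex, $d$ the graph distance and $X$ the simple random walk from $\rho$. Put
$$\Delta_n=\max_{j\le n}d(\rho,X_j),\qquad \sigma_r=\min\{j:d(\rho,X_j)>r\}.$$
Let $\mathcal R_r$ be the effective resistance from $\rho$ to the vertices at distance greater than $r$. Probabilities are over both the map and the walk.

**Previous results.**

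* Benjamini and Curien [BC] proved $\Delta_n\le n^{1/3+o(1)}$ on the UIPQ and conjectured the exponent $1/4$. Curien and Marzouk [CM] slightly improved the exponent $1/3$.
* For the type II UIPT, Gwynne and Miller [GM1] proved $\mathcal R_r\le(\log r)^C$ and $\Delta_n\ge n^{1/4}(\log n)^{-C}$ with high probability. Gwynne and Hutchcroft [GH] then proved $\Delta_n=n^{1/4+o(1)}$ almost surely.
* Lee [L] gave a second proof of that result. Both proofs use an encoding by a walk with independent steps, and both papers explicitly leave the UIPQ open.
* Holden [H] proved an invariance principle, modulo time change, for tree-weighted maps. The preprints [O] announce convergence to Liouville Brownian motion for tree-weighted and FK–Ising maps. These models lie in other universality classes. For the continuum analogue of our models, see the heat kernel bounds of [AKKM].

**Theorem 1.** *For the UIPQ and the UIPTs of types I, II and III, there are $c,C>0$ such that the following hold.*

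*(a) For all $n,r,\lambda\ge1$, each of the events*
$$\lambda^{-1}n^{1/4}\le 1+\Delta_n\le\lambda n^{1/4},\qquad \lambda^{-1}r^4\le\sigma_r\le\lambda r^4$$
*has probability at least $1-C\lambda^{-c}$.*

*(b) Almost surely, $n^{1/4}(\log n)^{-C}\le\Delta_n\le n^{1/4}(\log n)^C$ for all large $n$.*

*(c) For $r\ge2$, $\ \mathbb E\mathcal R_r\le C\log r$ and $\mathbb P(\mathcal R_r\le c\log r)\le Cr^{-c}$.*

For the type II UIPT, this replaces the factor $n^{o(1)}$ in [GH, Theorem 1.1] by a factor that is tight in $(0,\infty)$. For the UIPQ even the exponent is, to my knowledge, new, and it proves the Benjamini–Curien conjecture for its original model. The non-uniform models of [GH] are not treated here.

**Method.** The main step is to show that the discrete modulus of macroscopic paths is tight. If it were not, we could normalise at a record scale and obtain a diffuse family of rectifiable curves in the Liouville quantum gravity (LQG) embedding of the Brownian plane. At a density point these curves look like parallel lines. But the sphere has no foliation, and we use this to show that such a picture cannot persist at all scales near any point.

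Several tools are borrowed:

* Vertex modulus goes back to Cannon and He–Schramm.
* Covering space by good annuli follows [GM2].
* Blowing up families of positive modulus is in the spirit of Keith–Laakso.
* Section 7 combines Widman's hole filling with a sparse hierarchy in the style of Gács.
* Deducing speed bounds from annulus resistances and unimodularity follows [L].

## 2. Setting and quoted results

Until Section 8, $M$ is the type I UIPT or the UIPQ. For the UIPT let $G=M$. For the UIPQ, obtain $G$ by adding a vertex in each face and joining it to the four corners. Then $G$ is a one-ended triangulation containing $M$ isometrically. Write $V$ for its vertex set.

Balls $B(x,r)$ are subsets of $V$. The *hull* $B^\bullet(x,r)$ is the ball together with the finite components of its complement. Let $\mu(v)$ be the degree of $v$ in $M$, with $\mu=0$ at added vertices, and put $|S|=\sum_{v\in S}\mu(v)$.

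We use two elementary facts. First,
$$x\in B^\bullet(y,r)\text{ and }y\in B^\bullet(x,r)\quad\Longrightarrow\quad d(x,y)\le2r.\tag{2.1}$$
Otherwise $B(y,r)$ lies in a finite component of $V\setminus B(x,r)$, and $x$ is joined to infinity avoiding it.

Second, for finite connected $U$, let $\partial U$ be the set of neighbours of $U$ in the infinite component of $V\setminus U$. Then $\partial U$ is connected. Indeed, the edges from $U$ to that component form a dual cycle, and consecutive ones share a triangle.

**Modulus.** Paths are simple and are identified with their vertex sets. A weight $w\ge0$ is *admissible* for a family $\Gamma$ if $w(\gamma):=\sum_{v\in\gamma}w(v)\ge1$ for all $\gamma\in\Gamma$. Let $\operatorname{Mod}\Gamma$ and $\operatorname{Mod}^*\Gamma$ be the minima of $\sum w(v)^2$ and $\sum\deg_G(v)w(v)^2$ over admissible weights. Both are subadditive. For finite $\Gamma$, convex duality gives
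$$(\operatorname{Mod}\Gamma)^{-1}=\min\sum_v\mathbb P(v\in\gamma)^2,\tag{2.2}$$
where the minimum is over random elements $\gamma$ of $\Gamma$. In particular, two families of modulus greater than 1 contain a pair of disjoint paths, one from each.

Let $Z(S,r)$ and $Z^*(S,r)$ be the two moduli of the family of paths in $S$ whose endpoints are at $d$-distance at least $r$.

We quote the following results. The LQG inputs are stated in Section 4.

**(I1) Mass transport and degrees** [AS, BC, S]. For $F\ge0$ defined from the unrooted map,
$$\mathbb E\sum_v\mu(v)F(\rho,v)=\mathbb E\sum_v\mu(v)F(v,\rho).$$
The same holds for types II and III. The root degree has an exponential tail.

**(I2) Scaling limits** [LG, Mi, LP, CL1, Bz, W]. Scale distances by $r^{-1}$ and counting measure by $r^{-4}$. Then $M$ converges in law to the Brownian plane, up to constants, in the local Gromov–Hausdorff–Prokhorov sense. The uniform map $M_n$ with $n$ edges converges in the same way, with $r=n^{1/4}$, to the Brownian sphere, which is homeomorphic to $S^2$. The limit measures are non-atomic and have full support. In particular, for each $\Lambda$,
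$$r^4\Big/\min_{x\in B(\rho,\Lambda r)}|B(x,r)|,\quad r\ge1,\quad\text{is tight},\tag{2.3}$$
and $B(\rho,\Lambda r)$ is covered by a tight number of balls of radius $r$.

**(I3) Peeling** [A, CL2, Bd, C]. We use Angel's peeling for the UIPT and Budd's edge peeling for the UIPQ, filling in finite holes. This gives finite explored maps $\mathfrak e_0\subset\mathfrak e_1\subset\cdots$. Let $P_n$ be the perimeter of $\mathfrak e_n$ (the half-perimeter for the UIPQ).

* At a stopping time, the conditional law of the unexplored part depends only on $P_n$.
* $(P_n)$ is a Markov chain with $P_0\le2$ and steps at most $+1$. The process $n^{-2/3}P_{\lfloor nt\rfloor}$ converges to a spectrally negative $3/2$-stable process conditioned to stay positive.
* A step $-k\le 0$ has conditional probability at most $C(k+1)^{-5/2}$. Given this step, more than $x$ edges are revealed with probability at most $C(k+1)^3x^{-3/2}$. A step $+1$ reveals one face.
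* Peeling next to a given boundary vertex removes it from the boundary within two steps with conditional probability at least $c$.

**(I4) Finite and infinite maps.** If $E$ depends only on the ball of radius $r$ about $\rho$, then
$$\mathbb P\big(M_n\in E,\ \text{a component of the complement of }B(\rho,r+10)\text{ contains half the vertices}\big)\le C\,\mathbb P(M\in E).$$
This is the usual comparison of the laws of explored regions; see [CL3] for triangulations. It rests on one enumerative fact. The number of fillings of size $k$ of a hole of perimeter $p$ is asymptotic to $c_p\alpha^kk^{-5/2}$, and is at most a constant times this, uniformly in $p$. For quadrangulations the number is
$$3^k\frac{(2p)!}{p!(p-1)!}\,\frac{(2k+p-1)!}{k!(k+p+1)!}.$$
Uniformity holds because this decreases in $p$ after division by $2^p(2p)!/(p!(p-1)!)$.

**(I5) Cores.** In the type I UIPT, take the vertices that cannot be separated from infinity by deleting one (respectively two) other vertices. They span a loopless (respectively simple) subtriangulation $M'$, the *core*. Each component of the remaining vertices is finite and is attached to one vertex or two adjacent vertices. Hence $M'$ is isometrically embedded.

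Conditioned on an event of positive probability on which $\rho\in M'$, the core is the UIPT of type II (respectively III). See [AS] for the passage from II to III. The passage from I to II is the same, since the core at the root of a finite uniform triangulation is uniform given its size. The event has positive probability because a loop separating the root from infinity forces $P_n=1$ for some $n$.

## 3. Independence across scales

We peel as follows. Select a boundary vertex closest to $\rho$ in $\mathfrak e_n$, peel next to it until it leaves the boundary, and repeat. Let $H_n$ be the distance from $\rho$ to the boundary. It is nondecreasing, and all boundary vertices are at distance in $[H_n,H_n+2]$. No new boundary vertex at distance $H_n$ in $\mathfrak e_n$ is created.

Let $\tau_p$ be the hitting time of $p\ge2$ by $(P_n)$. Let $\theta_r$ be the first time that $H_n\ge r$ and $P_n\ge2$. The height does not change in a step from $P_n=1$. So $\mathfrak e_{\theta_r}$ is contained in $B^\bullet(\rho,r+4)$ and determines $B^\bullet(\rho,r-5)$.

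There is a function $\varepsilon(\kappa)$, tending to $0$ with $\kappa$, such that for $\kappa\sqrt p\ge1$,
$$\mathbb P\big(H_{\tau_{4p}}-H_{\tau_p}\le\kappa\sqrt p\ \big|\ \text{the past at }\tau_p\big)\le\varepsilon(\kappa).\tag{3.1}$$
Indeed, before $\tau_{4p}$ each increase of the height takes $O(p)$ steps in conditional mean. So with probability $1-O(\sqrt\kappa)$, within $\sqrt\kappa\,p^{3/2}$ steps either $\tau_{4p}$ occurs or the height gains more than $\kappa\sqrt p$. The first alternative has probability tending to $0$ with $\kappa$, by the scaling limit of $(P_n)$.

**Lemma 2.**

*(i) For every $b$, $\ \mathbb P(\max_{n\le\theta_r}P_n>\lambda r^2)\le C_b\lambda^{-b}$.*

*(ii) The number $N_p$ of edges of $\mathfrak e_{\tau_p}$ satisfies $\|N_p\|_{7/5}\le Cp^2$. Also $\big\||B^\bullet(\rho,r)|\big\|_{4/3}\le Cr^4$.*

*(iii) The radius of $\mathfrak e_{\tau_p}$ about $\rho$, divided by $\sqrt p$, is tight.*

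*Proof.* (i) Take $r$ to be an integer. If the perimeter reaches $4^ar^2$ by time $\theta_r$, the event in (3.1) occurs with $p=4^jr^2$ and $\kappa=3\cdot2^{-j}$ for every $1\le j<a$. The product of the bounds decays superexponentially in $a$.

(ii) The variables $\tau_p/p^{3/2}$ are tight. Since upward steps have size one, this holds uniformly over starting points below $p$, so the tails are uniformly exponential. For $1\le q<3/2$, the number of edges revealed by a step before $\tau_p$ has conditional $q$-th moment at most
$$C\sum_{k\le p}k^{2q-5/2}\le Cp^{2q-3/2}.$$
Subtract the conditional means and apply the von Bahr–Esseen inequality. This gives
$$\|N_p\|_q\le C\sqrt p\,\|1+\tau_p\|_q+C(p^{2q-3/2}\,\mathbb E\tau_p)^{1/q}\le Cp^2.$$
Next, $|B^\bullet(\rho,r)|\le2N_{4^ar^2}$ for the first $a\ge1$ with $\tau_{4^ar^2}>\theta_{r+5}$. Sum over $a$, using (i) and Hölder's inequality.

(iii) The boundary lies in a band of distances of width 2. So if the radius exceeds $\lambda\sqrt p$, then $\mathfrak e_{\tau_p}$ contains a ball of radius $\lambda\sqrt p/3$ centred in $B(\rho,\lambda\sqrt p)$. For large $\lambda$ this is unlikely, by (ii) and (2.3). ∎

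Let $E\subset V$ be defined from the unrooted map. Apply (I1) to $F(u,v)=1_{\{v\in E,\ d(u,v)\le R\}}/|B(v,R)|$. We get
$$\mathbb E\big[|E\cap B(\rho,R)|/|B(\rho,2R)|\big]\le\mathbb P(\rho\in E).$$
By Cauchy–Schwarz and Lemma 2(ii),
$$\mathbb P\big(|E\cap B(\rho,R)|\ge uR^4\big)\le C\sqrt{\mathbb P(\rho\in E)/u}.\tag{3.2}$$

A property of a finite set $S\subset V$ is *$r$-local* if it depends only on the faces meeting the $r$-neighbourhood of $S$, up to homeomorphisms of the plane. Such a property may refer to which side contains infinity.

**Grafting.** Suppose the perimeter at a stopping time is $p\ge2$. Given the past, couple $M$ with an unconditioned copy $\widetilde M$ so that the unexplored part of $M$ equals that of $\widetilde M$ at its time $\tau_p$. A set at distance more than $r+5$ from the explored part has the same $r$-local properties in both maps. Its distance to the explored part is also the same.

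Fix $K\ge16$ and define the *shell*
$$\mathcal S(x,r)=B(x,Kr)\setminus B^\bullet(x,4r).$$
Suppose an $r$-local property is given for each dyadic $r$, and call the sets having it *$r$-defects*. The scale $r$ is *dirty* for $x$ if $\mathcal S(x,r)$ contains an $r$-defect, and *clean* otherwise.

**Lemma 3.** *Given $K$ and $b,\eta>0$, there are $\Lambda,\epsilon,C>0$ with the following property. Let $J$ consist of $m$ consecutive powers of two, the smallest being $r_0\ge16$. Suppose that*
$$\mathbb P\big(B(\rho,\Lambda r)\text{ contains an }r\text{-defect}\big)\le\epsilon\qquad(r\in J).\tag{3.3}$$
*Then with probability at least $1-C2^{-bm}$, every $x\in B(\rho,4^mr_0)$ has at most $\eta m$ dirty scales in $J$.*

**Lemma 4.** *For every $b$ and all $R\ge1$, $u\in(0,1)$,*
$$\mathbb P\big(|B(x,s)|<us^5/R\text{ for some }x\in B(\rho,R),\ 1\le s\le R\big)\le C_bu^b.$$

*Proof of both lemmas.* **Step 1.** We prove Lemma 3 for $x=\rho$ only, with the enlarged shells $B(\rho,(K+1)r)\setminus B^\bullet(\rho,3r)$.

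Call $r$ *wide* if $P_{\theta_r}>4^ar^2$. This implies the event in (3.1) with $p=4^{a-1}r^2$ and $\kappa=6\cdot2^{-a}$. Hence $k$ given scales are all wide with probability at most $\varepsilon(6\cdot2^{-a})^k$.

If $r$ is not wide, graft at time $\theta_r$. By (3.3) and Lemma 2(iii), the conditional probability that $r$ is dirty is at most $2\epsilon$, provided $\Lambda$ is large in terms of $a,\epsilon,K$. Whether $r$ is dirty is determined at time $\theta_{2^\ell r}$, where $\ell=\lceil\log_2(K+3)\rceil$. So $k$ given scales are all dirty and not wide with probability at most $(2\epsilon)^{k/\ell}$.

Take $k=\lceil\eta m/2\rceil$ and sum over the at most $2^m$ sets of scales. The claim follows for $a$ large and $\epsilon$ small.

**Step 2.** Apply Step 1 with $K=16$ to the defects $\{v\}$ with $|B(v,r)|<c_br^4$. By (2.3), condition (3.3) holds for small $c_b$. If $uR^4\ge1$, there are at least $\frac14\log_2(1/u)-O_b(1)$ dyadic $r\in[16,R/18]$ with $c_br^4\ge uR^4$. If one of them is clean, then $|B(\rho,R)|\ge uR^4$. Therefore
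$$\mathbb P(|B(\rho,R)|<uR^4)\le C_bu^b\quad\text{for every }b.$$

It suffices to prove Lemma 4 for dyadic $s$. Suppose $|B(x,s)|<us^5/R$, with $s$ minimal for this $x$. Then $s\ge2$ and $|B(x,s/2)|\ge us^5/(32R)$. Moreover, every $y\in B(x,s/2)$ has $|B(y,s/2)|<us^5/R$. By (3.2), this has probability at most
$$C_b\Big(\frac{(us/R)^b}{u(s/R)^5}\Big)^{1/2}.$$
Summing over $s$ proves Lemma 4, since $b$ is arbitrary.

**Step 3.** If $x$ has more than $\eta m$ dirty scales, then so does every $y\in B(x,r_0)$ for the enlarged shells. Put $R=2\cdot4^mr_0$. By Lemma 4, all the balls $B(x,r_0)$ have volume at least $c2^{-11m}R^4$, except with probability $C_b2^{-bm}$. Now apply (3.2) and Step 1 with exponent $2b+11$. ∎

If $B^\bullet(\rho,r)\not\subset B(\rho,\lambda r)$ and $\lambda\ge4$, the hull contains a ball of radius $\lambda r/3$ centred in $B(\rho,\lambda r)$. Lemmas 2(ii) and 4 therefore give
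$$\mathbb P\big(B^\bullet(\rho,r)\not\subset B(\rho,\lambda r)\big)\le C/\lambda.\tag{3.4}$$

## 4. Round scales in the Brownian plane

We use the following facts about the $\sqrt{8/3}$-LQG metric.

* Up to a constant factor, the Brownian plane is $(\mathbb C,D,0)$, where $D$ is the metric of the quantum cone [MS]. Away from $0$, its field is a whole-plane Gaussian free field (GFF) plus a continuous function.
* The metric is a length metric inducing the Euclidean topology. It is locally determined by the field and is covariant under translations and dilations. Adding a continuous function $f$ to the field multiplies the length element by $e^{f/\sqrt6}$. See [DFGPS].
* For the GFF, the identity is locally $\chi$-Hölder in both directions, with $\chi=1/100$. The internal distance between disjoint nontrivial continua in a connected open set has all positive and negative moments [DFGPS, Theorems 1.7 and 1.9].

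Write $\mathbb D(z,t)$ for Euclidean discs and $\mathbb A(z,t)=\{w:t\le|w-z|\le4t\}$. Call $(r,t)$ a *round pair* at $z$ if, for all $w,w'\in\mathbb A(z,t)$,
$$5r\le D(z,w)\le Kr,\qquad 5\Big(\frac{2|w-w'|}t\Big)^{1/\chi}\le\frac{D(w,w')}r\le K\Big(\frac{|w-w'|}t\Big)^{\chi}.\tag{4.1}$$

**Lemma 5.** *There are constants $K\ge16$ and $c_*>0$ such that almost surely, for every $z\ne0$ and all large $m$, at least $c_*m$ of the numbers $r=2^{-1},\dots,2^{-m}$ belong to a round pair at $z$.*

*Proof.* First let $D$ be the metric of a whole-plane GFF $h$. For $y\in\mathbb C$ and $t>0$, put $U(y,t)=\{t/4<|\cdot-y|<8t\}$, and let $D^U$ be the internal metric of this annulus. Define the following quantities, with all circles centred at $y$.

* $a$ is the distance between the circles of radii $0.6t$ and $0.9t$.
* $\ell$ is the infimal length of a loop separating these circles, plus the distance between the circles of radii $0.5t$ and $2.1t$.
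* $Y=\log(1+\ell/a)$.
* $\Xi$ is the least constant such that, whenever $|w-y|,|w'-y|\in[t/2,5t]$,
$$D^U(w,w')\le\Xi a\Big(\frac{|w-w'|}t\Big)^\chi,\qquad \min\{D^U(w,w'),D(w,\partial U)\}\ge\frac a\Xi\Big(\frac{|w-w'|}t\Big)^{1/\chi}.$$

Both bounds then hold for $D(w,w')$. The pair $(\Xi,Y)$ is finite and is determined by $h|_U$ modulo constants. Its law does not depend on $(y,t)$. The variable $Y$ has all exponential moments, since a loop can be built from finitely many crossings.

There is a universal $p$ such that, for nonnegative functions $F_k$ of $h|_{U(y,2^{-k})}$ modulo constants,
$$\mathbb E\prod_{k\le m}F_k\le\prod_{k\le m}\|F_k\|_p.\tag{4.2}$$
By [CDP, Theorem 1], this inequality holds for jointly Gaussian vectors whose covariance is at most $p$ times its block-diagonal part. It passes to fields by approximation.

To check the covariance condition, let $\varphi_k$ have mean zero and be supported in $U_k=U(y,2^{-k})$. A smooth $f$ on $U_k$ extends to $\mathbb C$ with comparable Dirichlet energy, uniformly in $k$. Since the $U_k$ have bounded overlap,
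$$\Big(f,\sum\varphi_k\Big)\le C\sum_k\operatorname{Var}(h,\varphi_k)^{1/2}\|\nabla f\|_{L^2(U_k)}\le C\Big(\sum_k\operatorname{Var}(h,\varphi_k)\Big)^{1/2}\|\nabla f\|_2.$$
Taking the supremum over $f$ gives the condition.

Let $(\Xi_k,Y_k)$ correspond to $t=2^{-k}$, and call $k$ *bad* if $\max(\Xi_k,Y_k)>K_0$. Put $c_1=\chi/5$ and choose $\lambda$ with $e^{\lambda c_1}=16$. By (4.2), for large $K_0$,
$$\mathbb E\exp\Big(\lambda\sum_{k\le m,\ k\text{ bad}}Y_k\Big)\le2^m.$$
Markov's inequality and Borel–Cantelli show that almost surely, for large $m$,
$$\sum_{k\le m,\ k\text{ bad}}Y_k\le c_1m\qquad\text{for all }y\in2^{-m-4}\mathbb Z^2\cap\mathbb D(0,m).$$

Fix $z$, let $y$ be the nearest such grid point, and put $s(t)=D(z,\partial\mathbb D(z,t))$. For $t=2^{-k}$ with $k\le m$ we have $s(t)\ge a$ and $s(2t)\le s(t)+\ell$. Hence
$$g_k:=\log\frac{s(2t)}{s(t)}\le Y_k.$$
Hölder continuity gives $\sum_{k\le m}g_k\ge3c_1m$ for large $m$. So at least $c_1m/K_0$ indices $k\le m$ are not bad and have $g_k\ge c_1$.

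For these indices, $a\le s(t)\le\ell/(e^{c_1}-1)\le Ca$, and the two Hölder bounds hold on $\mathbb A(z,t)$ with constant $K_0$. The corresponding values $s(t)$ differ pairwise by factors of at least $e^{c_1}$. For large $m$ they lie in $[2^{-2m/\chi},s(1)]$.

Near $z\neq0$, the metric of the cone is within a factor 2 of a constant multiple $\lambda_zD$. For each selected $k$, let $r$ be the largest power of two below $\lambda_za/C'$, where $C'$ is a large deterministic constant. Then $(r,t)$ is round for the cone once $t$ is small, with a deterministic $K$. Each $r$ arises from boundedly many $k$, and the lemma follows. ∎

## 5. Flat balls are rare

Write $d_H$ for Hausdorff distance. A ball $B(v,r)$ is *$(L,\delta)$-flat* if there is a map $\pi:B(v,2r)\to\mathbb C$ with two properties.

**(F1)** For all $x,y$, $\ |\pi x-\pi y|\le L(d(x,y)/r)^\chi+\delta$ and $d(x,y)/r\le L|\pi x-\pi y|^\chi+\delta$.

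**(F2)** For every horizontal segment $I$ in the $1/L$-neighbourhood of $\pi(B(v,r))$, the paths $\gamma\subset B(v,2r)$ with $d_H(\pi\gamma,I)\le\delta$ have modulus greater than 1.

Flatness is a $4r$-local property of $v$. It is also *hereditary*. Given $L$ and $\kappa>0$, there is $L'$ such that, for small $\delta$, if $B(v,r)$ is $(L,\delta)$-flat, $r'\ge\kappa r$ and $d(v,v')+r'\le r$, then $B(v',r')$ is $(L',\delta/\kappa)$-flat. To see this, restrict $\pi$. For large $L'$, (F1) forces the relevant paths to stay in $B(v',2r')$.

**Proposition 6.** *For all $L$ and $\Lambda$,*
$$\lim_{\delta\to0}\limsup_{r\to\infty}\mathbb P\big(B(v,r)\text{ is }(L,\delta)\text{-flat for some }v\in B(\rho,\Lambda r)\big)=0.$$

*Proof.* We work along an arbitrary sequence with $r\to\infty$ and $\delta\to0$.

**Step 1: a sphere is not flat everywhere.** Suppose finite planar graphs, with distances divided by $r$, converge in the Gromov–Hausdorff sense to a topological sphere $S$. We claim that eventually some ball of radius $r$ is not $(L,\delta)$-flat.

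Suppose otherwise, and cover $S$ by finitely many open balls $U_a$ of radius $1/2$. By (F1), along a subsequence the corresponding maps, suitably translated, converge to continuous injections $\pi_a$. By invariance of domain these are charts. We show that their transition maps send horizontal segments into horizontal lines.

If not, there is an arc $\alpha\subset U_a\cap U_b$ that is horizontal for $\pi_a$ and on which $\operatorname{Im}\pi_b$ is not constant. Shorten $\alpha$ so that, in the chart $\pi_b$, it crosses a small closed rectangle from top to bottom and avoids the vertical sides. Let $\beta$ be the horizontal midline of this rectangle. By (F2) and (2.2), there are *disjoint* graph paths converging to $\alpha$ and $\beta$ in the Hausdorff sense.

Draw $K_5$ in $S$ as follows. Four vertices are the endpoints of $\alpha$ and $\beta$. They are joined by these two arcs and by the four arcs of the rectangle's boundary. The fifth vertex lies outside the rectangle and is joined to them by disjoint arcs. The only non-adjacent edges that meet are $\alpha$ and $\beta$.

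Approximate the other eight edges by graph paths. This gives a continuous map from $K_5$ into a planar graph under which non-adjacent edges have disjoint images. That contradicts the van Kampen (Hanani–Tutte) theorem.

So the charts define a topological foliation of $S^2$ by curves. No such foliation exists [Kn], which proves the claim.

**Step 2: positive probability.** Let $N(r)$ be the event that some $v$ with $6r\le d(\rho,v)\le10r$ has $B(v,r)$ not $(L,\delta)$-flat. Consider $M_n$ with $n\sim\lambda r^4$, where $\lambda$ is a large constant. Add face vertices as before. By (I2) and Step 1, the following eventually hold together with probability at least $1/2$.

* Every ball of radius $r$ contains at least $cn$ vertices of $M_n$.
* The complement of every ball of radius $20r$ has a component containing half of these vertices.
* Some ball $B(v,r)$ is not flat.

Given the unrooted map, the root edge is uniform. So with probability at least $c/2$, the root is within distance $r$ of a chosen vertex at distance $\lfloor8r\rfloor$ from $v$. By (I4), in the infinite map
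$$\liminf\mathbb P(N(r))\ge c_0>0,$$
where $c_0$ does not depend on $L$.

**Step 3: probability tending to one.** Fix $k$ and a small $\kappa$, and put $r_j=\kappa^{k-j}r/20$ for $0\le j\le k$. By heredity there are $L'$ and $\delta'\to0$ with the following property. If $B(\rho,r)$ is $(L,\delta)$-flat, then none of the events
$$N_j=\{B(v,r_j)\text{ is not }(L',\delta')\text{-flat for some }v\in B(\rho,11r_j)\}$$
occurs. The event $N_j$ is determined at time $\theta_{16r_j}$.

By Lemma 2(i), the perimeter at time $\theta_{16r_{j-1}}$ is at most $\kappa r_j^2$, except with probability $C\kappa$. When it is, graft at that time. For small $\kappa$, Lemma 2(iii) shows that the explored part of $\widetilde M$ has radius at most $r_j$ with probability at least $1-c_0/4$. Step 2, applied in $\widetilde M$ with $(L',\delta')$, then gives $N_j$ conditional probability at least $c_0/2$. Thus
$$\limsup\mathbb P\big(B(\rho,r)\text{ is }(L,\delta)\text{-flat}\big)\le(1-c_0/2)^k+Ck\kappa.$$
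Letting $\kappa\to0$ and then $k\to\infty$ shows that the left side is zero, for every $L$.

**Step 4.** If $B(v,r)$ is flat, then $B(v',r/2)$ is flat with adjusted parameters for every $v'\in B(v,r/2)$. The proposition now follows from Step 3, (2.3) and (3.2). ∎

## 6. Tightness of the modulus

**Theorem 7.** *For every $\Lambda$, the variables $Z(B(\rho,\Lambda r),r)$, $r\ge1$, are tight.*

*Proof.* Take $K,c_*$ from Lemma 5, and choose $L\ge4K$ with $4K(2/L)^\chi<1$. Take $\Lambda,\epsilon$ from Lemma 3 with parameters $K+1$, $b=1$ and $\eta=c_*/3$. We may increase $\Lambda$ and decrease $\epsilon$. So it suffices to show that the quantiles
$$q(r)=\inf\{x:\mathbb P(Z(B(\rho,\Lambda r),r)>x)\le\epsilon\}$$
are bounded over dyadic $r$. Suppose not, and choose $R_i=2^{n_i}$ with
$$q_i:=q(R_i)=\max_{r\le R_i}q(r)\to\infty.$$

**Step 1: a deterministic setting.** We use two kinds of $r$-defect.

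* Sets $S$ with $Z(S,r)>q_i$. These satisfy (3.3) for $r\le R_i$.
* Singletons $\{v\}$ such that $B(v,r/4)$ is $(L,\delta)$-flat. By Proposition 6 we can fix $\delta<1/L$ so that these satisfy (3.3) for all large $r$.

By Lemma 3 and (3.4), there are $m_0$ and $\Lambda'$ such that, for large $i$, the following hold together with probability at least $\epsilon/2$.

1. $Z(B(\rho,\Lambda R_i),R_i)\ge q_i$.
2. $B^\bullet(\rho,(\Lambda+5)R_i)\subset B(\rho,\Lambda'R_i)$.
3. For $m_0\le m\le n_i/2$ and every $x\in B(\rho,(\Lambda+2)R_i)$, at most $2c_*m/3$ of the scales $R_i/2,\dots,R_i/2^m$ are dirty of either kind.

Couple copies $G_i$ of $G$ so that $(G_i,d/R_i)$ converges almost surely to $(\mathbb C,D)$. With positive probability, 1–3 hold for infinitely many $i$. Fix such an outcome for which the conclusion of Lemma 5 holds, and pass to that subsequence.

Let $\iota_i$ be Gromov–Hausdorff approximations from $G_i$ to $(\mathbb C,D)$, on a ball of sufficiently large fixed rescaled radius. Put
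$$F_0=\{z:1/8\le D(0,z)\le\Lambda+1\}.$$
Call a round pair $(r,t)$ at $z$ *clean in $G_i$* if $\iota_i^{-1}\mathbb A(z,t)$ contains no $rR_i$-defect of either kind. We claim:

> $(*)$ For every $z\in F_0$ and $\zeta>0$ there is a finite list of round pairs at $z$, all with $t<\zeta$, such that for every large $i$ one of them is clean in $G_i$.

Choose $x_i$ with $\iota_ix_i\to z$, and let $(r,t)$ be round at $z$. The outward ray from a point of $\mathbb A(z,t)$ stays at $D$-distance at least $5r$ from $z$. Approximating this ray by a graph path and using property 2, we get
$$\iota_i^{-1}\mathbb A(z,t)\subset B(x_i,(K+1)rR_i)\setminus B^\bullet(x_i,4rR_i)$$
for large $i$. Now fix a large $m$. By Lemma 5 and property 3, at least $c_*m/3$ of the round scales among $2^{-1},\dots,2^{-m}$ are clean. One of these has $r\le2^{-c_*m/3}$. By (4.1), small $r$ forces small $t$. This proves $(*)$.

**Step 2: a diffuse family of rectifiable curves.** A path with endpoints at distance at least $R_i$ has an endpoint at distance at least $R_i/2$ from $\rho$. Keep the part from that endpoint until the path has first moved distance $R_i/4$. By property 1 and (2.2), we obtain random paths $\gamma_i$, with endpoints $R_i/4$ apart and $\iota_i\gamma_i\subset F_0$, such that
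$$\sum_v\mathbb P(v\in\gamma_i)^2\le1/q_i.\tag{6.1}$$
Only these paths are random from now on.

Let $F\subset F_0$ be compact, and let $F^\zeta$ be its Euclidean $\zeta$-neighbourhood. For $z\in F$, let $t_z$ be the smallest radius in the list $(*)$. Finitely many discs $\mathbb D(z,t_z/3)$ cover $F$. For large $i$, choose a clean pair $(r,t)$ at each of their centres, and apply the Vitali covering lemma to the discs $\mathbb D(z,t/3)$. This gives clean pairs $(r_j,t_j)$ at points $z_j$, depending on $i$. The discs $\mathbb D(z_j,t_j)$ cover a fixed neighbourhood of $F$, and
$$\sum_jt_j^2\le3\operatorname{Leb}(F^\zeta).$$

Let $\phi_j$ be the optimal weight for $Z(\iota_i^{-1}\mathbb A(z_j,t_j),r_jR_i)$, so that $\|\phi_j\|_2^2\le q_i$. Put $w_i=\max_jt_j\phi_j$. By (6.1) and Cauchy–Schwarz,
$$\mathbb E\,w_i(\gamma_i)\le\sqrt{3\operatorname{Leb}(F^\zeta)}.\tag{6.2}$$

Follow $\gamma_i$. When its image lies in some $\mathbb D(z_j,t_j)$, start a *piece*. End the piece when the image leaves the closed disc $\overline{\mathbb D}(z_j,4t_j)$, and repeat from there.

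The image of a piece has diameter at most $10t_j$. By (4.1), the interior of each completed piece contains a path in $\iota_i^{-1}\mathbb A(z_j,t_j)$ with endpoints at least $r_jR_i$ apart. This path has $w_i$-weight at least $t_j$. Hence
$$\sum_{\text{pieces}}t_j\le w_i(\gamma_i)+\zeta.\tag{6.3}$$

First take $F=F_0$, so that the pieces cover $\gamma_i$, and let $\zeta\to0$ slowly with $i$. By (6.2) and (6.3), $\iota_i\gamma_i$ is uniformly $o(1)$-close to a polygon of bounded expected length. By Arzelà–Ascoli, a subsequence converges in law, modulo parametrisation, to a non-constant rectifiable curve $\gamma\subset F_0$. Pass to this subsequence and realise the convergence almost surely.

For general $F$, the slightly enlarged pieces cover $\gamma\cap F$. So its one-dimensional Hausdorff content is at most $C\liminf_i(w_i(\gamma_i)+\zeta)$. Fatou's lemma and (6.2) give
$$\operatorname{Leb}(F)=0\quad\Longrightarrow\quad\mathcal H^1(\gamma\cap F)=0\ \text{ almost surely}.\tag{6.4}$$

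**Step 3: parallel segments.** Call a compact set $A\subset\mathbb C$ *fast* if, for every $\zeta>0$, the paths of $G_i$ whose images are within Hausdorff distance $\zeta$ of $A$ have modulus tending to infinity. Hausdorff limits of fast sets are fast.

Every subcurve of a curve in the support of the law of $\gamma$ is fast. Indeed, $\gamma_i$ has a subpath close to it with probability at least some $p>0$. Conditioning on this event in (6.1) gives modulus at least $p^2q_i$.

For rational $\vartheta$ and $t_0>0$, let $E_{\vartheta,t_0}$ be the set of $z\in F_0$ with the following property. For every $0<t\le t_0$, the segment with midpoint $z$, angle $\vartheta$ and length $2t$ is within Hausdorff distance $\delta t/5$ of a fast set. These sets are compact.

In arclength parametrisation, $\gamma$ has a unit derivative at almost every time. So $\mathcal H^1$-almost every point of $\gamma$ lies in some $E_{\vartheta,t_0}$. By (6.4), one of these sets has positive area. Rotate the plane so that $\vartheta=0$, and let $z$ be a density point of this set.

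It follows that for all small $t$, every horizontal segment in $\mathbb D(z,4t)$ of length at most $2t$ is within Hausdorff distance $2\delta t/5$ of a fast set.

**Step 4: contradiction.** By $(*)$, there is a round pair $(r,t)$ at $z$, with $t$ this small, which is clean for infinitely many $i$. Choose $y$ with $|y-z|=5t/2$ and vertices $v_i$ with $\iota_iv_i\to y$. Put $r'=rR_i/4$ and $\pi=\iota_i/t$.

By (4.1), the $D$-ball of radius $r$ about $y$ lies in $\mathbb D(y,t/2)$, and $\pi$ satisfies (F1) on $B(v_i,2r')$ for large $i$.

If $I$ is as in (F2), then $tI\subset\mathbb D(y,t)$. By Step 3 and compactness, finitely many fast sets approximate all such segments within $3\delta t/5$. So for large $i$ and every such $I$, the paths with $d_H(\pi\gamma,I)\le\delta$ have modulus greater than 1. By (4.1), their vertices lie within distance
$$(K(2/L)^\chi+o(1))\,rR_i<r'$$
of $B(v_i,r')$. Thus (F2) holds too.

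Hence $\{v_i\}$ is a defect in $\iota_i^{-1}\mathbb A(z,t)$ for all large $i$. This contradicts cleanness. ∎

## 7. Large degrees do not matter

Edge conductance is controlled by $\operatorname{Mod}^*$. Bounding all degrees by their maximum would lose a logarithm, which we now avoid.

**Theorem 8.** *For every $\Lambda\geq 1$, the variables $Z^*(B(\rho,\Lambda r),r)$, $r\ge1$, are tight.*

From now on shells have $K=16$. By Theorem 7, we can fix $Q\ge1$ so that Lemma 3, with $\eta=1/2$ and $b=3000$, applies to the $s$-defects $Z(S,s)>Q$.

**Lemma 9.** *Let $S_1,S_2$ be connected sets at distance more than $20s$, neither contained in $B^\bullet(x,16s)$, with $V\setminus S_2$ finite. Let $w$ be the optimal weight for the modulus of the paths from $S_1$ to $S_2$, and put $\nu(A)=\sum_Aw^2$. If $s$ is clean for $x$, then*
$$\nu(B(x,4s))\le\frac{Q^2}{1+Q^2}\,\nu(B(x,16s)).$$

*Proof.* Write $\mathcal S=\mathcal S(x,s)$ and let $\phi$ be optimal for $Z(\mathcal S,s)$. Let $f(v)$ be the least $\phi$-weight of a path from $B^\bullet(x,8s)$ to $v$, not counting vertices of that hull.

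For $0<t<1$, the set $\{f<t\}$ is finite and connected. Its boundary $\partial\{f<t\}$ is a connected subset of $B(x,10s)\setminus B^\bullet(x,8s)$. A vertex $v$ lies in this boundary only if $f(v)-\phi(v)<t\le f(v)$. Averaging over $t$, we find such a boundary $\Sigma$ with
$$w(\Sigma)\le\sum_vw(v)\phi(v)\le\sqrt{Q\nu(\mathcal S)}.$$

Let $O$ be the component of $V\setminus\Sigma$ containing $B^\bullet(x,8s)$. If $S_1$ or $S_2$ meets $O$, then it meets $\Sigma$. So at most one of them meets $O$.

We claim that
$$w'=\max\{w1_{V\setminus B(x,4s)},\ w(\Sigma)\phi\}$$
is admissible. It suffices to consider a path $\gamma$ from $S_1$ to $S_2$ that meets $B(x,4s)$. It has an endpoint outside $O$, so it crosses $\mathcal S\cap O$ from distance $4s+1$ to distance $8s$. Thus $w'(\gamma\cap O)\ge w(\Sigma)$. The set $(\gamma\setminus O)\cup\Sigma$ is connected and meets both $S_1$ and $S_2$. Therefore
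$$1\le w(\gamma\setminus O)+w(\Sigma)\le w'(\gamma).$$

Optimality of $w$ now gives $\nu(B(x,4s))\le Q\,w(\Sigma)^2\le Q^2\nu(\mathcal S)$. This implies the lemma. ∎

Let $L_0$ be large and $L_{j+1}=L_j^{21/20}$. Put $\mathcal B_0=\{v:\deg_Gv>\log^2L_0\}$, a subset of $V(M)$. Let $\mathcal B_{j+1}$ consist of those $v\in\mathcal B_j$ satisfying at least one of the following.

* (a) $\deg_Gv>\log^2L_{j+1}$.
* (b) More than half of the dyadic scales in $[3L_j,L_{j+1}/100]$ are dirty for $v$.
* (c) $\mathcal B_j$ meets $B(v,L_{j+1}/2)\setminus B^\bullet(v,4L_j)$.

By induction, membership of $\mathcal B_j$ is $L_j$-local.

**Lemma 10.** *If $L_0$ is large enough, then $\mathbb P(\rho\in\mathcal B_j)\le L_j^{-100}$ for all $j$.*

*Proof.* The case $j=0$ follows from the degree tail. Assume the bound for $j$. At the root, (a) and (b) have probability $O(L_j^{-110})$, by (I1) and Lemma 3.

For (c), explore until time $\theta_{2L_j}$, which determines whether $\rho\in\mathcal B_j$. By Lemma 2(i), the perimeter is then at most $L_{j+1}^2$, except with probability $O(L_j^{-110})$. Graft at this time. By Lemma 2(ii), the explored part of $\widetilde M$ has at most $L_j^{15}$ edges, except with probability $O(L_j^{-10})$.

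In that case (c) forces $\mathcal B_j$ to meet $B(\rho,2L_j^{15})$ in $\widetilde M$. By (3.2), this has probability $O(L_j^{30}L_j^{-50})$. Altogether,
$$\mathbb P(\rho\in\mathcal B_{j+1})\le CL_j^{-110}\le L_{j+1}^{-100}.\qquad∎$$

*Proof of Theorem 8.* Let $k$ be maximal with $L_k\le r^{1/5}$, so that $L_k^{-100}\le r^{-19}$. With probability tending to one as $r\to\infty$, the following hold.

* $B^\bullet(\rho,2\Lambda r)\subset B(\rho,r^{1.01})$, by (3.4).
* $\mathcal B_k$ misses $B(\rho,r^{1.01})$, by Lemma 10 and (3.2).
* $|B^\bullet(v,r^{1/5})|<r^{3.9}$ for all $v\in V(M)\cap B(\rho,r^{1.01})$. This follows from Lemma 2(ii) and (3.2), since $\frac43(3.9-0.8)>4.04$.
* $|B(x,r/10)|>r^{3.9}$ for all $x\in B(\rho,\Lambda r)$, by (2.3).

Assume these events. For $x\in B(\rho,\Lambda r)$, let $\Gamma_x$ be the family of paths from $S_1=B(x,r/10)$ to $S_2=V\setminus B^\bullet(x,r/5)$. Let $\nu$ be as in Lemma 9. It is supported in $B(\rho,r^{1.01})$, and
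$$\nu(V)=\operatorname{Mod}\Gamma_x\le Z(B(\rho,2\Lambda r),r/10).$$

Fix $j<k$ and put $E_j=(\mathcal B_j\setminus\mathcal B_{j+1})\cap B(\rho,r^{1.01})$. For $v\in E_j$, the volume bounds show that $S_1\not\subset B^\bullet(v,L_{j+1})$. Since (b) fails, we can iterate Lemma 9 over $c\log L_j$ non-overlapping clean scales. For some fixed $\alpha>0$, this gives
$$\nu(B(v,12L_j))\le CL_j^{-\alpha}\,\nu(B(v,L_{j+1}/6)).$$

Since (c) fails, (2.1) shows that two points of $E_j$ are at distance at most $8L_j$ or more than $L_{j+1}/2$. Take a maximal $12L_j$-separated subset of $E_j$. Its small balls cover $E_j$ and its large balls are disjoint. Hence $\nu(E_j)\le CL_j^{-\alpha}\nu(V)$.

Since (a) fails on $E_j$,
$$\operatorname{Mod}^*\Gamma_x\le\Big(\log^2L_0+C\sum_jL_j^{-\alpha}\log^2L_{j+1}\Big)\nu(V)\le C\,Z(B(\rho,2\Lambda r),r/10).$$

Finally, cover $B(\rho,\Lambda r)$ by a tight number of balls $B(x,r/10)$ centred in it. Consider a path in $B(\rho,\Lambda r)$ with endpoints $y,y'$ at distance at least $r$. By (2.1), we may assume $y'\notin B^\bullet(y,3r/10)$. The path then belongs to $\Gamma_x$ whenever $y\in B(x,r/10)$. Subadditivity and Theorem 7 finish the proof. ∎

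## 8. Proof of Theorem 1

The walk runs on $M'$, which is either $M$ or one of the cores in (I5). Conditioning on the event in (I5) changes only constants. Write $\operatorname{vol}'$ for the degree measure of $M'$ and $\operatorname{Cap}'$ for effective conductance in $M'$.

By Theorem 8, enlarge $Q$ so that Lemma 3, with $\eta=1/2$ and $b=50$, applies to the defects $Z^*(S,s)>Q$. "Clean" now refers to these defects.

Suppose $s$ is clean for $x$, with optimal weight $\phi$. Give each edge $uv$ the length $\phi(u)+\phi(v)$. Let $f_s$ be the resulting distance from $B^\bullet(x,4s)$, truncated at 1. Then
$$f_s=0\text{ on }B^\bullet(x,4s),\qquad f_s=1\text{ off }B^\bullet(x,16s),\qquad\sum_{\text{edges}}|\nabla f_s|^2\le2Q.\tag{8.1}$$

### Lower bound on the resistance

By Lemma 3 and (3.4), with probability $1-Cr^{-c}$ at least half of the dyadic scales in $[16,\sqrt r/16]$ are clean for $\rho$, and $B^\bullet(\rho,\sqrt r)\subset B(\rho,r)$. On any edge, at most four of the corresponding functions $f_s$ have nonzero gradient. Their average therefore has energy at most $C/\log r$. Hence $\mathcal R_r\ge c\log r$.

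### Lower bound on the exit time

We first show that for $s\ge1$,
$$\mathbb P\big(\operatorname{vol}'B(\rho,2s)\le us^4\big)\le Cu^{1/4}.\tag{8.2}$$
Let $E$ be the set of $x\in M'$ such that $|B(x,s)|\ge\sqrt u\,s^4$ and $B(x,2s)$ contains at most $us^4$ vertices of $M'$. Apply (I1) to
$$F(x,y)=\frac{1_{\{x\in E,\ d(x,y)\le s\}}}{\mu(x)\,|B(x,s)|}.$$
This gives $\mathbb E[1_{\{\rho\in E\}}/\mu(\rho)]\le\sqrt u$. Cauchy–Schwarz and Lemma 4 now give (8.2).

Let $\epsilon$ be small and put $n=\epsilon^7r^4$. We may assume $n\ge1$. Call $x\in M'$ *regular* if
$$\operatorname{vol}'B(x,\epsilon r)\ge\epsilon^6r^4\quad\text{and}\quad\operatorname{Cap}'\big(B(x,2\epsilon r),B(x,r/2)^c\big)\le2Q.$$
The root is regular with probability $1-C\epsilon^c$. For the first condition use (8.2). For the second, use (3.4) and (8.1) at a clean scale in $[\epsilon r,\sqrt\epsilon\,r]$.

For disjoint $S_1,S_2$, decomposing at the last visit to $S_1$ before $S_2$ and using stationarity gives
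$$\sum_{x\in S_1}\operatorname{vol}'(x)\,\mathbb P_x(\text{hit }S_2\text{ by time }n\mid M')\le n\operatorname{Cap}'(S_1,S_2).\tag{8.3}$$

Let $e(x)$ be the quenched probability that the walk from $x$ leaves $B(x,r)$ by time $n$. Mass transport in $M'$ gives
$$\mathbb P(\rho\text{ regular},\ \sigma_r\le n)=\mathbb E\sum_{\substack{x\in B(\rho,\epsilon r)\\x\text{ regular}}}\frac{\operatorname{vol}'(x)\,e(x)}{\operatorname{vol}'B(x,\epsilon r)}.$$
If $x_0$ occurs in this sum, all the other $x$ lie in $B(x_0,2\epsilon r)$. By (8.3) for the two sets at $x_0$, the sum is at most $2Qn/(\epsilon^6r^4)=2Q\epsilon$. Thus
$$\mathbb P(\sigma_r\le\epsilon^7r^4)\le C\epsilon^c.$$

### Upper bounds

Let $g$ be the voltage of the unit current in $M'$ from $\rho$ to $B(\rho,r)^c$, with $g=0$ on the latter set. Then
$$\mathcal R_r=g(\rho),\qquad\mathbb E[\sigma_r\mid M']=\sum_v\operatorname{vol}'(v)g(v).$$
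For the UIPQ, extend $g$ to each added vertex by the maximum over its neighbours, and let $G'=G$. For triangulations let $G'=M'$.

For $0<t<g(\rho)$, the set $U_t=\{g>t\}$ is finite and connected and contains $\rho$. Let $\Sigma_t=\partial U_t$, taken in $G'$. It is a connected subset of $V(M)\cap B(\rho,r+2)$. It separates $U_t$ from infinity in $G$; for the cores this uses (I5).

For any measurable $T\subset(0,g(\rho))$ and any weight $\phi$,
$$\phi(\Sigma_t)\ge1\text{ for all }t\in T\quad\Longrightarrow\quad\operatorname{Leb}T\le C\|\phi\|_2^2.\tag{8.4}$$
To see this, put $g_T=\operatorname{Leb}(T\cap[0,g])$. Its energy in $M'$ is at most $\sum\nabla g_T\nabla g=\operatorname{Leb}T$. Its energy in $G'$ is therefore at most $C\operatorname{Leb}T$. So
$$\operatorname{Leb}T\le\int_T\phi(\Sigma_t)\,dt\le\sum_v\phi(v)\max_{u\sim v}|g_T(u)-g_T(v)|\le C\|\phi\|_2\sqrt{\operatorname{Leb}T},$$
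which proves (8.4).

For dyadic $s\ge1$, let $T_s=\{t:s\le1+\operatorname{diam}\Sigma_t<2s\}$. This set is empty if $s>2r+5$. We claim that
$$\mathbb E\int_{T_s}|U_t|^\beta\,dt\le Cs^{4\beta},\qquad\beta\in\{0,1/10\}.\tag{8.5}$$

Let $\ell(x)$ be the largest dyadic scale in $[16,s/100]$ that is clean for $x$, or $0$ if there is none. Put
$$W(y)=\max\{|B(x,\ell(x))|^{-1}:x\in V(M)\cap B(y,s)\}.$$
Apply Lemma 3 to the $m$ largest of these scales, and Lemma 4 with $u=2^{-m}$. We get
$$\mathbb P(s^4W(\rho)>C2^{6m})\le C2^{-50m}.$$
If there are fewer than $m$ scales, this is trivial because $W\le1$. Hence $\|W(\rho)\|_6\le Cs^{-4}$.

For $t\in T_s$ choose $x_t\in\Sigma_t$. When $s\ge100$, use (2.1) to arrange that $\Sigma_t\not\subset B^\bullet(x_t,s/4)$. Going through these finitely many vertices in decreasing order of $\ell$, select centres $x_j$ greedily. With $\ell_j=\ell(x_j)$, the balls $B(x_j,\ell_j)$ are disjoint, and every $x_t$ lies in some $B(x_j,2\ell_j)$. Assign $t$ to such a $j$.

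If $\ell_j>0$, then $\Sigma_t$ crosses the clean shell $\mathcal S(x_j,\ell_j)$. If $\ell_j=0$, then $\Sigma_t$ contains $x_j$. In either case, (8.4) shows that the levels assigned to $j$ have measure at most $CQ$. For these levels, $\rho\in U_t\subset B^\bullet(y,3s)$ for every $y\in B(x_j,\ell_j)$. Consequently
$$\int_{T_s}|U_t|^\beta dt\le C\sum_y\mu(y)\,1_{\{\rho\in B^\bullet(y,3s)\}}\,|B^\bullet(y,3s)|^\beta\,W(y).$$
By mass transport, the expectation of the sum equals $\mathbb E[|B^\bullet(\rho,3s)|^{1+\beta}W(\rho)]$. Since $\frac65(1+\beta)\le\frac43$, Hölder's inequality and Lemma 2(ii) give (8.5).

Summing (8.5) with $\beta=0$ gives $\mathbb E\mathcal R_r\le C\log r$. This completes (c).

Next,
$$\mathbb E[\sigma_r\mid M]\le\int|U_t|\,dt\le|B(\rho,r)|^{9/10}\int|U_t|^{1/10}\,dt.$$
We have $\mathbb E|B(\rho,r)|\le Cr^4$, and by (8.5) the last integral has mean at most $Cr^{4/10}$. Three applications of Markov's inequality give $\mathbb P(\sigma_r>\lambda r^4)\le C\lambda^{-c}$.

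This proves the exit time statement in (a). The displacement statement follows because $\Delta_n>r$ exactly when $\sigma_r\le n$. Part (b) follows from (a), Borel–Cantelli along dyadic $n$, and monotonicity. ∎
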